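\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\HH}{\mathbb H}
\newcommand{\LL}{\mathcal L}
\newcommand{\NN}{\mathcal N}
\newcommand{\WW}{\mathcal W}
\newcommand{\EE}{\mathcal E}
\newcommand{\DD}{\mathcal D}
\newcommand{\mm}{\mathfrak m}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\ld}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\ft}{\widehat}
\newcommand{\wt}{\widetilde}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

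\title[Ill-posedness of NLS on the Heisenberg groups]
{Ill-posedness of nonlinear Schr\"odinger equations on the Heisenberg groups below the algebra threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The nonlinear Schr\"odinger equation on the Heisenberg group $\HH^d$ is locally well-posed in $H^s$ for $s>d+1$, where $H^s$ is an algebra. We show that this threshold cannot be lowered, although it lies above the scaling critical regularity. In every dimension, for every odd power and both signs, we prove:
(i) norm inflation at every initial datum for all $s<d+1$, except where a conservation law controls the norm;
(ii) arbitrarily large growth of the $H^s$-norm from small data for $s\ge d+1$;
(iii) in the defocusing case and for a range of $s$, instantaneous loss of regularity for generic data.
The proof transfers the dynamics of a resonant equation by scaling. In a semiclassical limit, the resonant equation becomes a system of conservation laws.
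\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the nonlinear Schr\"odinger equation (NLS) on the Heisenberg group $\HH^d=\C^d\times\R$, $d\ge1$:
\begin{equation}\label{NLS}
\begin{cases}
i\pa_tu-\LL u=\mu|u|^{p-1}u\\
u(0)=u_0.
\end{cases}
\end{equation}
The power $p\ge3$ is an odd integer, and $\mu=1$ (defocusing) or $\mu=-1$ (focusing). In the coordinates $(z,x)\in\C^d\times\R$, the sub-Laplacian is
\[
\LL=-\frac12\sum_{j=1}^d(Z_j\bar Z_j+\bar Z_jZ_j),\qquad Z_j=\pa_{z_j}+i\bar z_j\pa_x .
\]
Bahouri, G\'erard, and Xu \cite{BGX} observed that the linear equation has no dispersion: on an infinite dimensional subspace it is a transport equation in $x$. For this reason \eqref{NLS} is a basic model of a non-dispersive evolution, and it motivated the introduction of the cubic Szeg\H{o} equation \cite{GG10}.

We set $\|u\|_{H^s}=\|(1+\LL)^{s/2}u\|_{L^2}$, $\|u\|_{\dot H^s}=\|\LL^{s/2}u\|_{L^2}$, and $H^\infty=\bigcap_sH^s$. A solution on $[0,T]$ is called \emph{smooth} if it belongs to $C([0,T];H^\infty)$.

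\begin{definition}\label{DEF:NI}
We say that \emph{norm inflation} occurs in $H^s$ at $u_0\in H^s$ if, for every $\eps>0$, there are $0<T<\eps$ and a smooth solution $u$ on $[0,T]$ with
\[
\|u(0)-u_0\|_{H^s}<\eps\qquad\text{and}\qquad\|u(T)\|_{H^s}>\eps^{-1}.
\]
\end{definition}

Norm inflation rules out any extension of the smooth solution map that is continuous at $u_0$ with values in $C([0,T];H^s)$.

\subsection{NLS on the Heisenberg group}
Smooth solutions conserve the mass $\|u\|_{L^2}^2$ and the energy
\[
E(u)=\frac12\|u\|_{\dot H^1}^2+\frac\mu{p+1}\|u\|_{L^{p+1}}^{p+1}.
\]
The scaling $u\mapsto\ld^{\frac2{p-1}}u(\ld^2t,\ld z,\ld^2x)$ preserves the equation, and the associated critical regularity is
\[
s_{\rm crit}=d+1-\frac2{p-1}.
\]
In particular, the cubic equation on $\HH^1$ is energy-critical. The deterministic local theory rests on the following facts.

\begin{proposition}[\cite{Folland,BG,CRT}, Sobolev spaces on $\HH^d$]\label{PROP:alg}
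Let $s\ge0$. Then $C_c^\infty$ is dense in $H^s$, and $H^s\subset L^q$ if $2\le q<\infty$ and $s\ge(d+1)(1-\frac2q)$. If $s>d+1$, then $H^s\subset L^\infty$ and
\[
\|uv\|_{H^s}\lesssim\|u\|_{L^\infty}\|v\|_{H^s}+\|u\|_{H^s}\|v\|_{L^\infty}.
\]
\end{proposition}

By a fixed point argument, \eqref{NLS} is therefore locally well-posed in $H^s$ for $s>d+1$, and higher regularity persists.

For the cubic equation on $\HH^1$, the solution map is not smooth in $H^s$ when $s<2$; see \cite[Remark 2.12]{BGT} and \cite{GG10}. This excludes a fixed point argument, but it does not exclude well-posedness. Norm inflation for $0<s<s_{\rm crit}$ is accessible by the method of Christ, Colliander, and Tao \cite{CCT}; see also \cite{CG}. Gassot and Latocca \cite[Section 1.1]{GL} state as an open problem whether local well-posedness holds between the scaling exponent and the algebra exponent.

\subsection{Ill-posedness below the algebra threshold}
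We answer this question in the negative, for all $d$ and $p$.

Part (iii) below concerns weak solutions of the defocusing equation. By an \emph{admissible solution} we mean a distributional solution that is weakly continuous in time with values in $H^1\cap L^{p+1}$ and satisfies $E(u(t))\le E(u(0))$. These are the solutions produced by the usual compactness method.

\begin{theorem}[Ill-posedness of NLS on $\HH^d$]\label{THM:main}
Let $d\ge1$, let $p\ge3$ be odd, and let $\mu\in\{-1,1\}$.

\smallskip\noindent
{\rm(i) (Norm inflation, $s<d+1$).} Let $s<d+1$, with $s\ne0$ and $(d,p,s)\ne(1,3,1)$. Then norm inflation occurs in $H^s$ at every $u_0\in H^s$.

\smallskip\noindent
{\rm(ii) (Growth from small data, $s\ge d+1$).} Let $s\ge d+1$ and $\eps>0$. There is a smooth solution on some interval $[0,T]$ with $\|u(0)\|_{H^s}<\eps$ and $\|u(T)\|_{H^s}>\eps^{-1}$.

\smallskip\noindent
{\rm(iii) (Instantaneous loss of regularity).} Let $\mu=1$, $1<s<d+1$, and $s\ge(d+1)\frac{p-1}{p+1}$. For $u_0$ in a dense $G_\delta$ subset of $H^s$, every admissible solution with datum $u_0$ satisfies
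\[
\sup_{0\le t\le T}\|u(t)\|_{H^s}=\infty\qquad\text{for all }T>0.
\]
\end{theorem}

Both exceptions in (i) are necessary. The $L^2$-norm is conserved, and for $(d,p)=(1,3)$ the mass and the energy control the $H^1$-norm of small solutions. For the cubic equation on $\HH^1$, part (iii) covers the whole interval $1<s<2$ between the energy space and the algebra threshold.

We do not decide whether norm inflation occurs at the endpoint $s=d+1$. Well-posedness of the cubic equation in $H^1(\HH^1)$ is also not addressed here.

\subsection{Relation to the resonant equation}
Let $D=-i\pa_x$. Since $[\bar Z_j,Z_j]=-2D$, we have
\[
\LL=dD+\Box,\qquad\Box=-\sum_jZ_j\bar Z_j .
\]
The operators $\LL$ and $D$ commute, and $0\le\Box\le2\LL$. Let $\Pi$ be the Cauchy--Szeg\H{o} projector, that is, the orthogonal projector onto $\ker\Box$. Small solutions with data in $\ker\Box$ are governed by the resonant equation
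\begin{equation}\label{RES}
i\pa_tU=\mu\Pi(|U|^{p-1}U),\qquad U=\Pi U.
\end{equation}
For $(d,p)=(1,3)$, the traveling waves of \eqref{RES} were studied by Gassot \cite{Gassot}. The flow of \eqref{RES} conserves the $L^2$- and $\dot H^1$-norms. We show that it can multiply any other Sobolev norm by an arbitrarily large factor.

\begin{proposition}[Growth of Sobolev norms for the resonant equation]\label{PROP:RES}
Let $s\in\R\setminus\{0,1\}$ and $K>0$. There is a smooth solution $U$ of \eqref{RES} on some interval $[0,T_0]$ such that
\[
\|U(T_0)\|_{\dot H^s}>K\|U(0)\|_{\dot H^s}>0,
\]
and the spectral support of $U(0)$ for $\LL$ is a compact subset of $(0,\infty)$.
\end{proposition}

\subsection{Comments on the proofs and further remarks}
Our strategy is the one used by Choffrut and Pocovnicu \cite{CP} for the half-wave equation on $\R$, which builds on \cite{GG12,Poc,GTV}. One finds a slow effect in the resonant equation and transfers it to small solutions of the full equation. Scaling then makes the effect large and instantaneous, even above $s_{\rm crit}$. In \cite{CP} the slow effect is the separation of two explicit traveling waves, and the outcome is the failure of uniform continuity. Norm inflation requires instead the growth of a single solution, which is the content of Proposition \ref{PROP:RES}.

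We obtain this growth from a semiclassical limit. Throughout the paper we write
\[
p=2\ka+1,\qquad n=\ka+1 .
\]
Consider a solution of \eqref{RES}, radial in $z$, with mass density $\rho(t,x)$ and local frequency $k(t,x)/h$ in $x$. After a rescaling of time, one formally finds as $h\to0$ that
\begin{equation}\label{hydro}
\pa_t\rho+\frac{d\ka}n\pa_x(\rho^nk^{d\ka-1})=0,\qquad\pa_tk+\pa_x(\rho^\ka k^{d\ka})=0,
\end{equation}
while the squared $\dot H^s$-norm is proportional to $\int\rho k^s\,dx$. For $(d,p)=(1,3)$, the first equation is Burgers' equation. We use almost self-similar solutions of \eqref{hydro}, in which many scales contribute equally to $\int\rho k^s\,dx$. The integrand then changes at a rate proportional to $s(s-1)$.

The difficulty is to justify this limit over times of order $1/h$, on which Gronwall's inequality loses a factor $e^{C/h}$. We first construct approximate solutions with an error $e^{-c/h}$ for some small $c>0$. For this we use the analytic WKB method of G\'erard \cite{Gerard} and Thomann \cite{Thomann}, with Grenier's splitting into a real phase and a complex amplitude \cite{Grenier}. We then prove that plane waves are spectrally stable at all frequencies. This reduces the loss to $e^{\gamma/h}$ for every $\gamma>0$.

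\begin{remark}
Growth from small data, as in Theorem \ref{THM:main} (ii), was proved for the cubic NLS on $\T^2$ in \cite{CKSTT}. Norm inflation above the scaling critical regularity was recently obtained for the hyperbolic NLS on $\T^2$ by Shen and Wang \cite{SW}. Copies of resonant wave packets are also superposed in Chen's work \cite{Chen} on the half-wave equation. For norm inflation at general data and its Baire category form, see \cite{Oh,ST,CG}.
\end{remark}

\noindent{\it Organization of the paper.}
Section \ref{SEC:NI} derives Theorem \ref{THM:main} (i) and (ii) from Proposition \ref{PROP:RES}. Section \ref{SEC:RES} reduces Proposition \ref{PROP:RES} to a periodic problem, which is solved in Sections \ref{SEC:WKB} and \ref{SEC:stab}. Theorem \ref{THM:main} (iii) is proved in Section \ref{SEC:loss}.

\section{Norm inflation for NLS in $H^s(\HH^d)$, $s<d+1$}\label{SEC:NI}

In this section we assume Proposition \ref{PROP:RES}. We write $F(u)=|u|^{p-1}u$ and fix an integer $N>\max(d+1,s)$. Besides \eqref{NLS}, we consider
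\begin{equation}\label{Omega}
i\pa_tv-\Omega\,\Box v=\mu F(v),\qquad\Omega>0.
\end{equation}

The linear flows of both equations are unitary on the algebra $H^N$. Hence Gronwall's inequality gives the following principle. Suppose that a family $V$ is bounded in $C([0,T];H^N)$ and satisfies the Duhamel formula up to an error $o(1)$ in that space. Then the solution with datum $V(0)$ exists on $[0,T]$ and equals $V+o(1)$. It is smooth if $V(0)\in H^\infty$.

\begin{lemma}[Two limits]\label{LEM:limit}
Let $U\in C([0,T_0];H^\infty)$, and let $v$ solve \eqref{Omega} with $v(0)=U(0)$. Then $v\to U$ in $C([0,T_0];H^N)$ in each of the following cases:

{\rm(a)} $U$ solves \eqref{RES} and $\Omega\to\infty$;

{\rm(b)} $U$ solves $i\pa_tU=\mu F(U)$ and $\Omega\to0$.
\end{lemma}

\begin{proof}
In case (b), the error in the Duhamel formula for $U$ is $O(\Omega)$. In case (a), we have $\Box U=0$, so the error is, up to a constant factor,
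\[
\int_0^te^{-i(t-t')\Omega\Box}(1-\Pi)F(U(t'))\,dt'.
\]
For fixed $G\in H^N$, the spectral theorem and dominated convergence give
\[
\int_{t_1}^{t_2}e^{it'\Omega\Box}(1-\Pi)G\,dt'\longrightarrow0\quad\text{in }H^N,
\]
uniformly in $t_1,t_2\in[0,T_0]$. It remains to approximate $F(U)$ uniformly by step functions of time.
\end{proof}

Let $\tau_a$ denote translation by $a$ in the variable $x$.

\begin{lemma}[Superposition]\label{LEM:sup}
Let $u^0,\dots,u^M$ be smooth solutions of \eqref{NLS} on $[0,T]$. For large $a$, the solution with datum $\sum_j\tau_{ja}u^j(0)$ is smooth on $[0,T]$, and it equals $\sum_j\tau_{ja}u^j+o(1)$ in $C([0,T];H^N)$ as $a\to\infty$. Moreover, the functions $\tau_{ja}u^j(t)$ are asymptotically orthogonal in $H^s$.
\end{lemma}

\begin{proof}
By density of $C_c^\infty$, we have $\|G_1\,\tau_aG_2\|_{H^N}\to0$ as $|a|\to\infty$, uniformly for $G_1,G_2$ in compact subsets of $H^N$. Thus the cross terms in $F(\sum_j\tau_{ja}u^j)$ tend to zero. The last claim holds because $\tau_a\to0$ weakly on $H^s$.
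\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:main} {\rm(i)} and {\rm(ii)}]
Let $A,\ld>0$ and $\Omega=\ld^2A^{1-p}$. If $v$ solves \eqref{Omega}, then
\[
u(t,z,x)=A\,v\big(A^{p-1}t,\ld z,\ld^2(x-dt)\big)
\]
solves \eqref{NLS}, and
\[
\|u(t)\|_{H^s}=A\ld^{s-d-1}\big\|(\ld^{-2}+\LL)^{s/2}v(A^{p-1}t)\big\|_{L^2}.
\]

Set $K=4\eps^{-2}$. If $s\ne1$, take $U$ and $T_0$ from Proposition \ref{PROP:RES}. If $s=1$, we follow \cite{CCT} and take $U=\varphi e^{-i\mu t\varphi^{p-1}}$, with $\varphi\in C_c^\infty$ real and nonzero. Its $\dot H^1$-norm grows linearly in $t$, so it exceeds $K\|\varphi\|_{\dot H^1}$ at some time $T_0$.

Let $v(0)=U(0)$ and $T=A^{1-p}T_0$. Suppose that $\ld\to\infty$ and that $\Omega$ behaves as in the corresponding case of Lemma \ref{LEM:limit}. Then
\begin{equation}\label{ratio}
\|u(0)\|_{H^s}=(1+o(1))A\ld^{s-d-1}\|U(0)\|_{\dot H^s},\qquad
\liminf\frac{\|u(T)\|_{H^s}}{\|u(0)\|_{H^s}}>K.
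\end{equation}
For the second statement, restrict $v(T_0)$ to a large compact spectral interval in $(0,\infty)$ and use its convergence in $L^2$.

To prove (ii), take $A=\frac\eps2\ld^{d+1-s}/\|U(0)\|_{\dot H^s}$. Since $A$ is bounded, $\Omega\to\infty$, and \eqref{ratio} gives the claim.

To prove (i), choose a smooth solution $u^0$ on an interval $[0,T_1]$, $T_1<\eps$, with $\|u^0(0)-u_0\|_{H^s}<\eps/2$. If $s\ne1$, fix $A$ so large that $T\le T_1$; then $\Omega\to\infty$. If $s=1$, then $d\ka>1$ by assumption, and we take $A=\ld^\theta$ with $1/\ka<\theta<d$; then $\Omega\to0$ and $T\to0$.

In both cases $\|u(0)\|_{H^s}\to0$. We fix $\ld$ so large that
\[
T\le T_1,\qquad\|u(0)\|_{H^s}<\eps/4,\qquad\|u(T)\|_{H^s}>K\|u(0)\|_{H^s}.
\]
Choose an integer $M$ with $\eps/4\le\sqrt M\,\|u(0)\|_{H^s}<\eps/2$, and apply Lemma \ref{LEM:sup} with $u^1=\dots=u^M=u$. For large $a$, the resulting solution starts within $\eps$ of $u_0$. Its norm at time $T$ exceeds $K\eps/4=\eps^{-1}$.
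\end{proof}

\section{Growth of Sobolev norms for the resonant equation}\label{SEC:RES}

We now reduce Proposition \ref{PROP:RES} to a statement about periodic functions of one variable.

On $\R$ we write $f(x)=\int e^{ix\xi}\ft f(\xi)\,d\xi$. On $\T_P=\R/P\Z$ the integral is replaced by a sum over $\frac{2\pi}P\Z$. In both cases, we use the Wiener algebra $\WW$ and a weighted norm:
\[
\|f\|_{\WW}=\int|\ft f(\xi)|\,d\xi,\qquad|f|_s^2=\int_{\xi>0}\xi^{s-d}|\ft f(\xi)|^2\,d\xi .
\]
Define
\[
\mm(\xi_1,\dots,\xi_p)=\Big(\frac{n\,(\xi_1-\xi_2+\dots+\xi_p)_+}{\xi_1+\xi_3+\dots+\xi_p}\Big)^d
\]
if all $\xi_j$ are positive, and $\mm=0$ otherwise. Let
\[
\NN(f)=\int\mm\,\ft f(\xi_1)\overline{\ft f(\xi_2)}\cdots\ft f(\xi_p)\,e^{ix(\xi_1-\xi_2+\dots+\xi_p)}\,d\xi_1\cdots d\xi_p .
\]
Since $0\le\mm\le n^d$, the associated $p$-linear operator is bounded on $\WW$. It is also bounded on $L^2$ in any one argument when the others lie in $\WW$. Hence
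\begin{equation}\label{1D}
i\pa_tf=\NN(f)
\end{equation}
is an ordinary differential equation in $\WW$, and it preserves the condition that the spectrum of $f$ lies in $\{\xi>0\}$. For periodic $f$ with positive spectrum and any $h>0$,
\begin{equation}\label{Nop}
\NN(f)=(hD)_+^d\big[\bar f^\ka\,(hD/n)^{-d}f^n\big].
\end{equation}

\begin{proposition}[Growth in the periodic setting]\label{PROP:per}
Let $s\notin\{0,1\}$ and $K>0$. There are $P,T>0$ and a solution $f\in C([0,T];\WW(\T_P))$ of \eqref{1D} such that $f(0)$ is a nonzero trigonometric polynomial with positive spectrum and $|f(T)|_s>K|f(0)|_s$.
\end{proposition}

This is proved in the next two sections. To use it, we need the link between \eqref{1D} on $\R$ and \eqref{RES}. Set
\[
\EE f(z,x)=\int_0^\infty e^{i\xi(x+i|z|^2)}\ft f(\xi)\,d\xi .
\]

\begin{lemma}\label{LEM:ext}
Let $f\in C([0,T];\WW(\R))$ solve \eqref{1D}, with $\ft f(0)$ bounded and compactly supported in $(0,\infty)$. Then $U(t)=\EE f(n^{-d}t)$ is a smooth solution of \eqref{RES} with $\mu=1$, and $\|\EE f\|_{\dot H^s}=c_{d,s}|f|_s$.
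\end{lemma}

\begin{proof}
At frequency $\xi$ in $x$, we have $\bar Z_j=\pa_{\bar z_j}+\xi z_j$. So $\ker\Box$ consists of the square integrable functions $G(z)e^{-\xi|z|^2}$ with $G$ entire, and it is trivial for $\xi<0$. Thus $\LL\EE f=d\,\EE Df$, and the formula for the norm follows from Plancherel's theorem.

For $\xi,\beta>0$, the projection of $e^{-\beta|z|^2}$ onto this kernel is $(\frac{2\xi}{\xi+\beta})^de^{-\xi|z|^2}$. Taking $\xi=\xi_1-\xi_2+\dots+\xi_p$ and $\beta=\xi_1+\dots+\xi_p$, we get
\[
\Pi F(\EE f)=n^{-d}\,\EE\NN(f).
\]

It remains to check smoothness. Let $W(\xi)=\xi^{-d/2}(1+\xi)^{N/2}$, and let $\xi_*$ be the largest of $\xi_1,\xi_3,\dots,\xi_p$. Since $\xi\le n\xi_*$, we have $W(\xi)\,\mm\lesssim W(\xi_*)$. Young's inequality then gives
\[
\|\EE\NN(f)\|_{H^N}\lesssim\|f\|_\WW^{p-1}\|\EE f\|_{H^N},
\]
together with its multilinear version. Hence every $H^N$-norm persists on $[0,T]$.
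\end{proof}

\begin{proof}[Proof of Proposition \ref{PROP:RES}]
Since $\mm$ is real, conjugating $\ft f$ changes the sign of the nonlinearity in \eqref{1D}. So we may take $\mu=1$. Let $f$ be given by Proposition \ref{PROP:per} with constant $2K$. The symbol $\mm$ is homogeneous of degree zero, so we may assume $P=2\pi$.

Fix $\chi\in C_c^\infty(\R)$ with $0\le\chi\le1$, $\chi=1$ on $[0,1]$, and $\int\chi^2\le2$. For each $X\in\R$, the function
\[
G(t,x,X)=\chi(X)f\big(\chi(X)^{p-1}t,x\big)
\]
solves \eqref{1D} on $[0,T]\times\T_{2\pi}$. As $f$ is a $C^\infty$ function of $t$ with values in $\WW$, the Fourier transform $\ft G(t,j,\zeta)$ in $(x,X)$ belongs to $C^1([0,T];L^1(\Z\times\R))$. It vanishes for $j\le0$.

For $\sigma>0$, let $G_\sigma(t,x)=G(t,x,\sigma x)$. This family is bounded in $\WW(\R)$, and
\[
\|i\pa_tG_\sigma-\NN(G_\sigma)\|_\WW\le\sum_{j_1,\dots,j_p\ge1}\int\big|\mm(\mathbf j+\sigma\boldsymbol\zeta)-\mm(\mathbf j)\big|\prod_{l=1}^p|\ft G(t,j_l,\zeta_l)|\,d\boldsymbol\zeta .
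\]
Since $\mm$ is bounded, and continuous on $(0,\infty)^p$, the right-hand side tends to zero in $L^1([0,T])$ as $\sigma\to0$.

Let $f_\sigma$ solve \eqref{1D} on $\R$ with datum $\chi_\sigma(\sigma x)f(0,x)$, where $\ft{\chi_\sigma}=\ft\chi\,\mathbf 1_{|\zeta|\le\sigma^{-1/2}}$. For small $\sigma$, this datum satisfies the hypothesis of Lemma \ref{LEM:ext}, and it equals $G_\sigma(0)+o(1)$ in $\WW$. By Gronwall's inequality, $f_\sigma$ exists on $[0,T]$ and $\|f_\sigma-G_\sigma\|_\WW\to0$. Consequently,
\[
\sigma\ft{f_\sigma}(T,j+\sigma\zeta)\longrightarrow\ft G(T,j,\zeta)\quad\text{in }L^1_{\rm loc}(d\zeta),\text{ for each }j.
\]
Fatou's lemma and Plancherel's theorem give
\[
\liminf_{\sigma\to0}2\pi\sigma|f_\sigma(T)|_s^2\ge\int|G(T,\cdot,X)|_s^2\,dX\ge|f(T)|_s^2 .
\]
On the other hand, $2\pi\sigma|f_\sigma(0)|_s^2\to\|\chi\|_{L^2}^2|f(0)|_s^2\le2|f(0)|_s^2$. We conclude by applying Lemma \ref{LEM:ext} to $f_\sigma$ with $\sigma$ small.
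\end{proof}

\section{Approximate solutions of the periodic equation}\label{SEC:WKB}

In this section we construct highly oscillating approximate solutions of
\begin{equation}\label{slow}
ih\pa_tf=\NN(f),\qquad0\le t\le1,
\end{equation}
which is \eqref{1D} on the time interval $[0,1/h]$.

\begin{proposition}[Basic construction]\label{PROP:WKB}
Let $s\notin\{0,1\}$ and $K>0$. There are constants $P,c,k_-,k_+>0$ and, for $h$ in a sequence tending to zero, $P$-periodic functions $g=e^{\ell+i\phi/h}$ with $\phi$ real, such that the following holds. Set
\[
k=\pa_x\phi,\qquad\omega=|g|^{2\ka},\qquad\wt g=\mathbf 1_{[k_-/2,\,2k_+]}(hD)\,g .
\]
Then, uniformly in $t\in[0,1]$ and $h$:

{\rm(i)} $\ell$, $k$, $\pa_t\ell$, $\pa_tk$ are periodic and bounded with all their $x$-derivatives. Moreover, $k_-\le k\le k_+$ and $\pa_t\phi=-\omega$.

{\rm(ii)} $g-\wt g$ and $ih\pa_t\wt g-\NN(\wt g)$ are $O(e^{-c/h})$ with all their $x$-derivatives.

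{\rm(iii)} $(hD/n)^{-d}\wt g^{\,n}=k^{-d}g^n+O(h)$ in $L^\infty$.

{\rm(iv)} $|\wt g(1)|_s>K|\wt g(0)|_s$ and $|\wt g(0)|_s\sim h^{(d-s)/2}$.
\end{proposition}

\begin{proof}
We use the unknowns $\ell$ and $\beta=\log k$, and we write
\[
\alpha=2\ka\Re\ell=\log\omega,\qquad\vartheta=d\alpha-\frac{\ka d(d+1)}{2n}\beta .
\]
In these variables, system \eqref{hydro} reads $\pa_t\ell=-\frac\omega k\pa_x\vartheta$, $\pa_t\beta=-\frac\omega k\pa_x\alpha$. We will choose, in this order, a large $R$, a large $L$, a small $\delta$, and finally a small $h$. Constants $C$ may depend on $R$, and constants $C_L$ on $R$ and $L$.

\medskip\noindent
\underline{Step 1}: The profile.

Set
\[
a=\ka(d+1-s),\qquad b=\ka^2d(d+1-2s),\qquad q=b-a .
\]
For $y\in\T_{2\pi}$, let $c_0(y)=\int_0^Re^{q\rho\cos y}\,d\rho>0$. Let $I(t,y)$ solve
\[
\pa_tI=c_0e^{-qI}\cos y,\qquad I(0,y)=0 .
\]
Explicitly, $e^{qI}=1-t+te^{qR\cos y}$ if $q\ne0$, and $I=tR\cos y$ if $q=0$. Thus $I$ is real analytic on $[0,1]\times\T_{2\pi}$, and $I(1,y)=R\cos y$.

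We parametrize $\T_P$ by $y$, where
\[
\frac{dx}{dy}=J(y):=Lc_0^{-1/n}e^{L(a-n)\sin y},\qquad P=\int_0^{2\pi}J\,dy .
\]
The profile is
\[
\alpha^0=La\sin y+\frac\ka n\log c_0-bI,\qquad\beta^0=Ln\sin y-aI,\qquad\ell^0=\frac{\alpha^0}{2\ka}.
\]
The corresponding function $\vartheta^0$ equals $\frac{Lb}{2\ka}\sin y$ plus a function independent of $L$. Using the identities
\[
\frac a\ka+(s-d)n+a-n=0,\qquad\frac b\ka+(s-d)a=\ka s(1-s),
\]
we find
\begin{align}
e^{\alpha^0-\beta^0}J^{-1}&=L^{-1}c_0e^{-qI},\label{speed}\\
e^{2\ell^0+(s-d)\beta^0}J&=Le^{\ka s(s-1)I}.\label{density}
\end{align}
Since $s(s-1)\ne0$, we can fix $R$ so large that
\begin{equation}\label{R}
\frac1{2\pi}\int_0^{2\pi}e^{\ka s(s-1)R\cos y}\,dy>2K^2e^{2+|s-d|}.
\end{equation}

\medskip\noindent
\underline{Step 2}: A truncated system.

Let $\WW_r$ be the algebra of functions of $y$ with norm $\|w\|_r=\sum_{j\in\Z}e^{r|j|}|\ft w(j)|$. Fix $r_0>0$, independent of $L$, such that $I$ and $\log c_0$ are bounded in $\WW_{2r_0}$. We write
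\[
w=(w_1,w_2)=(\ell-\ell^0,\beta-\beta^0),\qquad\|w\|_r=\|w_1\|_r+\|w_2\|_r,
\]
and assume for now that $\|w\|_r\le1$ for some $r\le r_0$.

Let $\mathbf P$ be the projector onto the $y$-frequencies $|j|\le\delta/h$, where $h\le\delta$. Define
\[
\DD=\frac hkD=-ihe^{-\beta}J^{-1}\pa_y,\qquad\wt\DD=\DD\,\mathbf P .
\]
For $1\le j\le d$, define the operators
\begin{align*}
\mathsf A_j\Psi&=\Psi+\big(\wt\DD(\ell+\alpha-j\beta)\big)\Psi+\wt\DD\Psi,\\
\mathsf B_j\Psi&=\Psi+\big(\wt\DD(\ell-\tfrac jn\beta)\big)\Psi+\tfrac1n\wt\DD\Psi .
\end{align*}
On $\WW_r$, they differ from the identity by at most $C_L\delta$ in norm. For small $\delta$ we can therefore set
\[
\Psi_0=1,\qquad\Psi_j=\mathsf B_j^{-1}\Psi_{j-1},\qquad\Phi=\mathsf A_1\cdots\mathsf A_d\Psi_d .
\]

Applied to the constant function $1$, each of $\mathsf A_j-1$ and $\mathsf B_j-1$ gives a function of norm at most $C_Lh(1+\|\pa_yw\|_r)$. Moreover,
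\[
\sum_{j=1}^d\Big[(\ell+\alpha-j\beta)-\big(\ell-\tfrac jn\beta\big)\Big]=\vartheta .
\]
Expanding the inverses in Neumann series, we obtain
\begin{equation}\label{Phi}
\begin{split}
\|\Psi_d-1\|_r&\le C_Lh(1+\|\pa_yw\|_r),\\
\|\Phi-1-\wt\DD\vartheta\|_r&\le C_L\delta h(1+\|\pa_yw\|_r).
\end{split}
\end{equation}

We now solve the system
\begin{equation}\label{sys}
ih\pa_t\ell=\omega(\Phi-1),\qquad\pa_t\beta=-\frac\omega k\pa_x\alpha,\qquad w(0)=0 .
\end{equation}
Put $\Gamma=c_0e^{-qI}$ and $Y=2\ka\Re w_1-w_2$. By \eqref{speed}, we have $\frac\omega k\pa_x=L^{-1}\Gamma e^Y\pa_y$. Thus \eqref{sys} is equivalent to
\begin{align*}
\pa_tw_1&=\frac b{2\ka}\Gamma\cos y-L^{-1}\Gamma e^Y\pa_y\mathbf P\vartheta-\frac{i\omega}h(\Phi-1-\wt\DD\vartheta),\\
\pa_tw_2&=a\Gamma\cos y-L^{-1}\Gamma e^Y\pa_y\alpha .
\end{align*}
The terms of size $L$ in $\vartheta^0$ and $\alpha^0$ cancel the first terms on the right, up to a factor $1-e^Y$. By \eqref{Phi}, the right-hand sides are therefore bounded in $\WW_r$ by
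\begin{equation}\label{CK}
C\|w\|_r+(CL^{-1}+C_L\delta)(1+\|\pa_yw\|_r).
\end{equation}

Choose $L$ large and then $\delta$ small, so that $\epsilon:=CL^{-1}+C_L\delta$ satisfies $\epsilon\le r_0/2$ and $\epsilon e^C\le1/2$. Let $r(t)=r_0(1-t/2)$. For any Fourier--Galerkin approximation of the system, \eqref{CK} gives
\[
\frac d{dt}\|w\|_{r(t)}\le C\|w\|_{r(t)}+\epsilon+\Big(\epsilon-\frac{r_0}2\Big)\|\pa_yw\|_{r(t)}\le C\|w\|_{r(t)}+\epsilon
\]
as long as $\|w\|_{r(t)}\le1$. So the approximations exist on $[0,1]$ and satisfy $\|w\|_{r_0/2}\le1/2$. By \eqref{CK}, their time derivatives are bounded in $\WW_{r_0/3}$. The Arzel\`a--Ascoli theorem yields a solution of \eqref{sys} with the same bounds, which are independent of $h$.

Finally, set
\[
\phi(t,x)=\int_0^xk(0,x')\,dx'-\int_0^t\omega(t',x)\,dt' .
\]
The second equation in \eqref{sys} says that $\pa_tk=-\pa_x\omega$, so $\pa_x\phi=k$. We restrict $h$ to the values for which $\int_0^Pk(0,x)\,dx\in2\pi h\Z$. Then $g=e^{\ell+i\phi/h}$ is periodic, (i) holds, and
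\begin{equation}\label{gt}
ih\pa_tg=\omega\Phi g .
\end{equation}

\medskip\noindent
\underline{Step 3}: The error.

The change of variables $y\mapsto x$ is analytic and independent of $h$. Hence $\ell$, $\beta$, $\Psi_j$, and $\mathsf A_j\cdots\mathsf A_d\Psi_d$ extend holomorphically, with uniform bounds, to a strip around the real $x$-axis.

Call a family of periodic functions \emph{negligible} if it is holomorphic and $O(e^{-c/h})$ in some fixed strip, uniformly in $t$, for some $c>0$. We write $\equiv$ for equality up to a negligible family. By shrinking the strip, one sees that negligibility is preserved by $\pa_x$, by bounded Fourier multipliers, and by multiplication by powers of $h$ or by bounded holomorphic functions. It is also preserved by multiplication by $g$ and $\bar g$, whose extensions are $O(e^{C_L|\Im x|/h})$. Furthermore, $\wt\DD\Psi\equiv\DD\Psi$ whenever $\Psi$ is bounded in $\WW_{r_0/2}$.

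Let $\Psi$ be bounded and holomorphic in a strip, and let $j\ge1$ be a fixed integer. We claim that
\begin{equation}\label{loc}
\Psi g^j\equiv\mathbf 1_{[jk_-/2,\,2jk_+]}(hD)(\Psi g^j).
\end{equation}
Indeed, if $h\xi$ is outside this interval, then $jk-h\xi$ has constant sign and modulus $\gtrsim1+h|\xi|$. In the integral defining the Fourier coefficient at $\xi$, shift the contour by $\pm i\rho$, according to this sign. The integrand is then $O(e^{-\rho|jk-h\xi|/h+C_L\rho^2/h})$. For small $\rho$, the coefficient is thus $O(e^{-c(1/h+|\xi|)})$, which proves \eqref{loc}. In view of \eqref{gt}, this gives $\wt g\equiv g$ and $\pa_t\wt g\equiv\pa_tg$.

For $\Psi$ bounded in $\WW_{r_0/2}$, the product rule gives
\[
\tfrac hnD(g^nk^{-j}\Psi)\equiv g^nk^{1-j}\,\mathsf B_j\Psi,\qquad
hD(\omega gk^{-j}\Psi)\equiv\omega gk^{1-j}\,\mathsf A_j\Psi .
\]
Iterating the first relation, we get $(hD/n)^d(g^nk^{-d}\Psi_d)\equiv g^n\equiv\wt g^{\,n}$. By \eqref{loc}, the nonpositive frequencies of $g^nk^{-d}\Psi_d$ are negligible. Therefore
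\[
(hD/n)^{-d}\wt g^{\,n}\equiv g^nk^{-d}\Psi_d ,
\]
and (iii) follows from \eqref{Phi} with $r=r_0/3$. Next, \eqref{Nop}, \eqref{loc}, and the second relation give
\[
\NN(\wt g)\equiv(hD)^d(\omega gk^{-d}\Psi_d)\equiv\omega g\Phi .
\]
Together with \eqref{gt}, this proves (ii).

\medskip\noindent
\underline{Step 4}: The norm.

For every polynomial $\Xi$, we have $\Xi(hD)\wt g=\Xi(k)g+O(h)$. Approximating $\xi^{(s-d)/2}$ uniformly by polynomials on $[k_-/2,2k_+]$ and using \eqref{density}, we obtain
\begin{align*}
h^{s-d}|\wt g(t)|_s^2&=\frac1P\int_0^P|g|^2k^{s-d}\,dx+o(1)\\
&=\frac LP\int_0^{2\pi}e^{\ka s(s-1)I}e^{2\Re w_1+(s-d)w_2}\,dy+o(1).
\end{align*}
At $t=0$ we have $I=0$ and $w=0$. At $t=1$ we have $I=R\cos y$ and $|w_1|,|w_2|\le1$. Hence (iv) follows from \eqref{R}.
\end{proof}

\section{Stability of the approximate solutions}\label{SEC:stab}

We now prove Proposition \ref{PROP:per}. The first lemma expresses the spectral stability of plane waves.

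\begin{lemma}\label{LEM:plane}
For $0\le\xi<1$ and $a_\pm=\frac{1\pm\xi}{1\pm\xi/n}$, we have
\[
\frac n2(a_+^d+a_-^d)-1\ge\ka(1-\xi^2)^{d/2}.
\]
\end{lemma}

\begin{proof}
We may assume $\xi>0$. Put $\varrho=\sqrt{1-\xi^2}$. Since $n\ge2$,
\[
\frac n2(a_++a_-)-1=\ka\Big(1-\frac{\xi^2/n}{1-\xi^2/n^2}\Big)\ge\ka\,\frac{4-3\xi^2}{4-\xi^2}\ge\ka\varrho .
\]
The last inequality follows from $(4-3\xi^2)^2-(1-\xi^2)(4-\xi^2)^2=\xi^6$. This settles the case $d=1$.

Next, $1-\xi\le(1+\xi)(1-\xi/2)^2$, so that
\[
0<a_-\le\frac{1-\xi}{1-\xi/2}\le\varrho\le1<a_+ .
\]
Let $\Lambda$ be the affine function that agrees with $t\mapsto t^d$ at $a_\pm$. It is increasing, and it dominates $t^d$ on $[a_-,a_+]$. Hence
\[
\frac{a_+^d+a_-^d}2=\Lambda\Big(\frac{a_++a_-}2\Big)\ge\Lambda\Big(\frac{1+\ka\varrho}n\Big)=\frac{\Lambda(1)+\ka\Lambda(\varrho)}n\ge\frac{1+\ka\varrho^d}n .\qedhere
\]
\end{proof}

From now on, $g$ and $\wt g$ are as in Proposition \ref{PROP:WKB}. We denote by $L^2_+$ the subspace of $L^2(\T_P)$ with positive spectrum, and by $\NN'$ the real-linear differential of $\NN$.

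\begin{lemma}[Subexponential growth]\label{LEM:lin}
Let $\gamma>0$ and let $h$ be small enough. Let $\mathcal R(t)$ be a continuous family of real-linear operators on $L^2_+$ of norm at most $h$. Then every solution in $L^2_+$ of
\[
ih\pa_tw=\NN'(\wt g)w+\mathcal Rw
\]
on a subinterval of $[0,1]$ satisfies $\|w(t)\|_{L^2}\le C_\gamma e^{\gamma/h}\|w(t')\|_{L^2}$ for $t'\le t$.
\end{lemma}

\begin{proof}
Let $\mathcal C$ be the space of continuous functions on $\R$ with finite limits at $\pm\infty$. We first express $\NN'(\wt g)$ through multipliers in $\mathcal C$, and then freeze the coefficients. All errors below are uniform in $t$.

\medskip\noindent
\underline{Step 1}: The linearized operator.

By \eqref{Nop}, we have $\NN'(\wt g)w=nN_1w+\ka N_2\bar w$, where
\begin{align*}
N_1w&=(hD)_+^d\big[\overline{\wt g}^{\,\ka}(hD/n)^{-d}(\wt g^{\,\ka}w)\big],\\
N_2\bar w&=(hD)_+^d\big[\overline{\wt g}^{\,\ka-1}\,\bar w\,(hD/n)^{-d}\wt g^{\,n}\big].
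\end{align*}

The function $\wt g^{\,\ka}w$ has spectrum in $\{h\xi\ge k_-/2\}$. For $0\le j\le d$, choose $b_j\in\mathcal C$ equal to $(\eta+i)^j(\eta/n)^{-d}$ for $\eta\ge k_-/2$. Also set $b(\eta)=\eta_+^d(\eta+i)^{-d}$. We write $(hD)_+^d=b(hD)(hD+i)^d$ and apply the Leibniz rule. Since $(hD)^j\overline{\wt g}^{\,\ka}=(-\ka k)^j\bar g^\ka+O(h)$ in $L^\infty$, this gives
\[
N_1w=\sum_{j=0}^d\binom dj\,b(hD)\big[(-\ka k)^{d-j}\bar g^\ka\,b_j(hD)(g^\ka w)\big]+O(h\|w\|_{L^2}).
\]

The bracket in $N_2\bar w$ has spectrum in $\{h\xi\le2nk_+\}$. With $b_*(\eta)=\min(\eta_+,2nk_+)^d$, Proposition \ref{PROP:WKB} (iii) gives
\[
N_2\bar w=b_*(hD)\big[k^{-d}\bar g^{\ka-1}g^n\bar w\big]+O(h\|w\|_{L^2}).
\]

Now put $w=gv$, so that $\|v\|_{L^2}\sim\|w\|_{L^2}$. We have $ih\pa_tg=(\omega+O(h))g$, and for $B\in\mathcal C$ and $j\in\Z$,
\[
e^{-ij\phi/h}B(hD)e^{ij\phi/h}=B(hD+jk).
\]
Thus, up to an error $O(h\|v\|_{L^2})$, the pair $(v,\bar v)$ solves a linear system whose entries are finite sums of products of two kinds of factors. These are multiplications by uniformly Lipschitz functions, and operators $B(hD+jk)$ with fixed $B\in\mathcal C$.

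\medskip\noindent
\underline{Step 2}: Freezing the coefficients.

Let $\theta_h$ be a real bump function on $\T_P$ of width $\sqrt h$, with $\|\theta_h\|_{L^2}=1$ and $\|\theta_h'\|_{L^2}\lesssim h^{-1/2}$. The map
\[
\Theta v(x,x')=\theta_h(x-x')v(x)
\]
is an isometry from $L^2(\T_P)$ into $L^2(\T_P^2)$. For a Lipschitz function $\psi$, we have $\Theta\psi-\psi(x')\Theta=O(\sqrt h)$ in operator norm.

Consider the self-adjoint operators $H=hD+jk$ and $H_0=hD_x+jk(x')$. Then $\Theta H-H_0\Theta=O(\sqrt h)$, and Duhamel's formula gives $\Theta e^{i\sigma H}-e^{i\sigma H_0}\Theta=O(|\sigma|\sqrt h)$. If $B'\in C_c^\infty$, we use the formula
\[
B(\eta)=B(0)+\int\frac{e^{i\sigma\eta}-1}{i\sigma}\,\ft{B'}(\sigma)\,d\sigma
\]
to get $\Theta B(H)-B(H_0)\Theta=O(\sqrt h)$. By uniform approximation, this difference is $o(1)$ for every $B\in\mathcal C$.

The frozen factors commute with each other. Multiplying them out, we find that $V=(\Theta v,\Theta\bar v)$ satisfies
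\begin{equation}\label{frozen}
ih\pa_tV=\mathsf M(t,x',hD_x)V+o(1)\|V\|_{L^2}.
\end{equation}
Here, with $\omega$ and $k$ evaluated at $(t,x')$ and $\xi=\eta/k$,
\[
\mathsf M(t,x',\eta)=\omega\begin{pmatrix}nm_1(\xi)-1&\ka m_2(\xi)\\-\ka m_2(-\xi)&1-nm_1(-\xi)\end{pmatrix}.
\]
The functions $m_1$ and $m_2$ vanish for $\xi\le-1$. For $\xi>-1$ they are
\[
m_1(\xi)=\Big(\frac{1+\xi}{1+\xi/n}\Big)^d,\qquad m_2(\xi)=\min\Big(1+\xi,\frac{2nk_+}k\Big)^d .
\]

\medskip\noindent
\underline{Step 3}: Iteration in time.

The matrix $\mathsf M$ has real eigenvalues. Indeed, it is triangular for $|\xi|\ge1$. For $|\xi|<1$, the discriminant of its characteristic polynomial is
\[
\omega^2\Big[\big(nm_1(\xi)+nm_1(-\xi)-2\big)^2-4\ka^2(1-\xi^2)^d\Big],
\]
which is nonnegative by Lemma \ref{LEM:plane}. Since $\mathsf M$ is uniformly bounded, its Schur form shows that $\|e^{-i\tau\mathsf M}\|\le1+C\tau$ for $\tau\ge0$.

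Choose $\tau_0$ with $2+C\tau_0\le e^{\gamma\tau_0}$. The matrix $\mathsf M$ is continuous in $t$, uniformly in all the variables and in $h$. So on a time interval of length $h\tau_0$ we may freeze $t$ in \eqref{frozen}, at the cost of another error $o(1)\|V\|_{L^2}$. For small $h$, Duhamel's formula shows that $\|V\|_{L^2}$ grows on such an interval by a factor of at most
\[
1+C\tau_0+o(1)\le e^{\gamma\tau_0}.
\]
At most $1+1/(h\tau_0)$ such intervals cover $[0,1]$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PROP:per}]
Apply Proposition \ref{PROP:WKB} with constant $2K$. Let $f$ solve \eqref{slow} in $\WW$ with $f(0)=\wt g(0)$, which is a trigonometric polynomial with positive spectrum. Set $w=f-\wt g$, and consider a time interval starting at $0$ on which $\|w\|_\WW\le h^p$.

By the Cauchy--Schwarz inequality, $\|\wt g\|_\WW\lesssim h^{-1/2}$. Hence, for $0\le\sigma\le1$ and small $h$,
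\[
\|\NN'(\wt g+\sigma w)-\NN'(\wt g)\|_{L^2\to L^2}\lesssim h^{-(p-2)/2}h^p=o(h).
\]
By Proposition \ref{PROP:WKB} (ii) and by translation invariance, we have
\[
ih\pa_tw=\int_0^1\NN'(\wt g+\sigma w)w\,d\sigma+O(e^{-c/h}),\qquad ih\pa_t(\pa_xf)=\NN'(f)\pa_xf .
\]
Lemma \ref{LEM:lin} applies to both equations. With $\gamma=c/4$, it gives
\[
\|w\|_{L^2}\lesssim h^{-1}e^{-3c/(4h)},\qquad\|\pa_xw\|_{L^2}\lesssim h^{-1}e^{c/(4h)}.
\]
As $w$ has mean zero, we obtain
\[
\|w\|_\WW\lesssim\|w\|_{L^2}^{1/2}\|\pa_xw\|_{L^2}^{1/2}\lesssim h^{-1}e^{-c/(4h)}=o(h^p).
\]
By continuity, $f$ exists on $[0,1]$ and these bounds hold there.

Finally, we keep only the frequencies $h\xi\in[k_-/2,2k_+]$ of $f(1)$. By Proposition \ref{PROP:WKB} (iv),
\[
|f(1)|_s\ge|\wt g(1)|_s-Ch^{(d-s)/2}\|w(1)\|_{L^2}>K|f(0)|_s
\]
for small $h$. The function $t\mapsto f(ht)$ is the required solution, with $T=1/h$.
\end{proof}

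This completes the proofs of Proposition \ref{PROP:RES} and of Theorem \ref{THM:main} (i) and (ii).

\section{Instantaneous loss of regularity for the defocusing NLS}\label{SEC:loss}

In this section $\mu=1$, and we prove Theorem \ref{THM:main} (iii). We need a weak--strong stability statement, whose proof follows the relative energy argument of Struwe \cite{Struwe}.

\begin{lemma}\label{LEM:ws}
Let $v$ be a smooth solution on $[0,T]$. Let $u_m$ be admissible solutions on $[0,T]$ with $u_m(0)\to v(0)$ in $H^1\cap L^{p+1}$. Then $u_m(T)\to v(T)$ in $L^2$.
\end{lemma}

\begin{proof}
Write $u=u_m$, $w=u-v$, and $\langle u,v\rangle=\Re\int u\bar v$. The equation reads $\pa_tu=-iE'(u)$, where $E'(u)=\LL u+F(u)$. By the uniform convexity of $|\cdot|^{p+1}$,
\[
\mathcal H:=E(u)-E(v)-\langle E'(v),w\rangle\gtrsim\|w\|_{L^{p+1}}^{p+1}.
\]

The function $w$ is bounded in $H^1\cap L^{p+1}$, and $\pa_tw$ is bounded in the dual space. Since $v$ is smooth, this justifies the identities
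\begin{align*}
\frac d{dt}\langle E'(v),w\rangle&=-\big\langle F(u)-F(v)-F'(v)w,\pa_tv\big\rangle,\\
\frac d{dt}\|w\|_{L^2}^2&=2\big\langle w,-i(F(u)-F(v))\big\rangle .
\end{align*}
As $v$ and $\pa_tv$ are bounded, both right-hand sides are at most $C_v\int(|w|^2+|w|^{p+1})$ in modulus. We also have $E(u(t))\le E(u(0))$, while $E(v)$ is constant. Gronwall's inequality therefore bounds $\mathcal H+\|w\|_{L^2}^2$ by a constant times its initial value, which tends to zero as $m\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:main} {\rm(iii)}]
By Proposition \ref{PROP:alg}, $H^s\subset H^1\cap L^{p+1}$. For $j\ge1$, consider the data in $H^s$ for which every admissible solution on $[0,1/j]$ satisfies
\[
\sup_{0\le t\le1/j}\|u(t)\|_{H^s}>j,
\]
and let $\mathcal G_j$ be the interior of this set.

Let $v$ be a smooth solution with $\|v(T)\|_{H^s}>j$ for some $T<1/j$. We claim that $v(0)\in\mathcal G_j$. Otherwise, there are admissible solutions $u_m$ with $u_m(0)\to v(0)$ in $H^s$ and $\|u_m(T)\|_{H^s}\le j$. Lemma \ref{LEM:ws} and weak lower semicontinuity then give $\|v(T)\|_{H^s}\le j$, a contradiction.

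By Theorem \ref{THM:main} (i), such data $v(0)$ are dense in $H^s$. Thus each $\mathcal G_j$ is open and dense. By Baire's theorem, $\bigcap_j\mathcal G_j$ is a dense $G_\delta$ set, and its elements have the required property.
\end{proof}

\end{document}
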